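\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tL}{{}^t\!L}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\bb}{\mathsf b}
\newcommand{\ww}{\mathsf w}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ima}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The Gevrey index in one space dimension]{The Gevrey index of hyperbolic systems with multiplicities in one space dimension}
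\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the critical Gevrey index of the Cauchy problem for every linear hyperbolic system in one space dimension whose coefficients, depending on time and space, belong to all Gevrey classes of order greater than one. The order, the size, the multiplicities and the lower order terms are arbitrary. The index is $\iota/(\iota-1)$, where $\iota$ measures the growth of the formal parametrix along nearly characteristic curves. The problem is well-posed below this index and is not solvable above it. In particular, we obtain a necessary and sufficient Levi condition for well-posedness in every Gevrey class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{CP}
\left\{\begin{array}{ll}
Lu=f, & (t,x)\in[0,T]\times\R,\\
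D_t^ju|_{t=0}=u_j, & 0\le j<d,
\end{array}\right.
\end{equation}
for an $m\times m$ system of order $d$,
\[
L=D_t^d+\sum_{j+k\le d,\ j<d}A_{jk}(t,x)D_t^jD_x^k,\qquad D=-i\partial.
\]
Put $r=md$. The system is assumed to be hyperbolic, that is,
\[
\det\Big(\tau^d+\sum_{j+k=d,\ j<d}A_{jk}\tau^j\eta^k\Big)=\prod_{i=1}^r\big(\tau+\lambda_i(t,x)\eta\big),
\]
where the speeds $\lambda_1\le\dots\le\lambda_r$ are real and bounded on $[-1,T+1]\times\R$. We write $\gamma^s$ for the Gevrey class of functions satisfying $|\partial^\nu f|\le C^{|\nu|+1}\nu!^s$ on each compact set. The coefficients are complex matrices with entries in
\[
\gamma^{1+}(\R^2)=\bigcap_{\sigma>1}\gamma^\sigma(\R^2).
\]
This is the natural class when all Gevrey orders are studied at once. It contains the analytic functions, and also functions with compact support or with zeros of infinite order.

By Bronshtein's theorem \cite{B2,Ka1}, the problem \eqref{CP} is well-posed in $\gamma^s$ for $s$ close to $1$. How far $s$ can be increased depends on the multiple roots and on the lower order terms. For first order systems with smooth coefficients depending only on $t$, in any dimension, Garetto and J\"ah \cite{GJ} reached every $s$. They assumed the condition
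\begin{equation}\label{KS}
\lambda_i^2+\lambda_j^2\le C(\lambda_i-\lambda_j)^2,\qquad i\ne j,
\end{equation}
of \cite{CO,KS}, together with Levi conditions modelled on \cite{GR} for the block Sylvester reduction of \cite{DS}. These hypotheses are sufficient but not necessary, and they leave aside dependence on $x$. Our aim is to find the exact range of $s$ for every system \eqref{CP}.

For scalar equations with constant multiplicities the answer is classical. By the work of Ivrii \cite{Iv1} and Komatsu \cite{Ko}, the critical index is $\iota/(\iota-1)$, where $\iota$ is the irregularity of the operator. For systems with constant multiplicities see Matsumoto \cite{Ma}. For variable multiplicities, Ivrii \cite{Iv2} found necessary conditions and the exact index of model equations, and Uchikoshi \cite{U} obtained well-posedness from a microlocal notion of irregularity. In two variables with analytic coefficients, Nishitani characterised $C^\infty$ well-posedness for second order equations and for $2\times2$ systems \cite{N1,N2}. For non-analytic coefficients the operator $D_t^2-D_xa(t,x)D_x$ is already difficult; see the partial results in \cite{N3,CN}. Sufficient conditions for equations and systems of special structure are given in \cite{Ka2,CNR,GJR,ST,RS}. To our knowledge, the Gevrey index was not known for general equations or systems with variable multiplicities.

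\subsection{Main results and scheme of the proof}

Let $x=g(t)$ be a curve and put $y=x-g(t)$. The curve is noncharacteristic where
\[
p_g(t)=\prod_{i=1}^r\big(\lambda_i(t,g(t))-g'(t)\big)
\]
does not vanish. Near such a point there are unique matrices $e_k(t,x)$ for which, formally in $\eta$,
\begin{equation}\label{ek}
L\Big(e^{i\eta y}\sum_{k\ge0}\eta^{-d-k}e_k\Big)=e^{i\eta y}\,\Id .
\end{equation}
Each $e_k$ is computed from finitely many derivatives of the coefficients. For example, if $L=D_t+AD_x+B$, then
\[
e_0=(A-g')^{-1},\qquad e_{k+1}=-(A-g')^{-1}Le_k .
\]

\begin{definition}
An \emph{arc of class $n$} is a triple $(g,I,\beta)$, where $I\subset[0,T]$ is a closed interval, $0<|I|\le1$, $0<\beta\le1$, and $g$ is a real polynomial of degree at most $n$ with $|g|+|g'|\le n$ on $I$, such that
\[
|\lambda_i(t,g(t))-g'(t)|\ge\beta\quad(t\in I,\ 1\le i\le r),\qquad \max_I|p_g|\le n\min_I|p_g| .
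\]
We put $h=\beta|I|$.
\end{definition}

\begin{definition}
The \emph{Levi condition} $(\mathrm L_\alpha)$ holds if there is $N$ such that, for all $n$ and $k$ and all arcs of class $n$,
\[
|e_k(t,g(t))|\le C_{n,k}\,h^{-\alpha k-N},\qquad t\in I .
\]
The \emph{irregularity} of $L$ is $\iota=\inf\{\alpha\ge1:(\mathrm L_\alpha)\text{ holds}\}$.
\end{definition}

The irregularity is finite, by \eqref{crude} below. Our main result is the following.

\begin{theorem}\label{main}
Let $s^*=\iota/(\iota-1)\in(1,\infty]$.
\begin{enumerate}[\rm(i)]
\item If $1<s<s^*$, then for all $f\in\gamma^s(\R^2)^m$ and $u_j\in\gamma^s(\R)^m$ the problem \eqref{CP} has a unique solution $u\in C^d([0,T],\gamma^s(\R))^m$.
\item If $s>s^*$, there is a compactly supported $f\in\gamma^s(\R^2)^m$ for which \eqref{CP}, with $u_j=0$, has no solution in $C^d([0,T]\times\R)^m$.
\end{enumerate}
In particular, \eqref{CP} is well-posed in $\gamma^s$ for every $s>1$ if and only if $\iota=1$.
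\end{theorem}

For scalar equations only $d$ functions need to be estimated. Define $l_0,\dots,l_d$ by
\[
L(e^{i\eta y}\,\Id)=e^{i\eta y}\sum_{j=0}^d\eta^{d-j}l_j .
\]

\begin{theorem}\label{scalar}
If $m=1$, then $\iota$ is the infimum of the numbers $\alpha\ge1$ such that, for every $n$ and along every arc of class $n$,
\begin{equation}\label{Lscalar}
|l_j|\le C_n\,h^{-\alpha j}\,|l_0|,\qquad 1\le j\le d .
\end{equation}
For systems with scalar principal part, \eqref{Lscalar} implies $\iota\le\alpha$.
\end{theorem}

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}[\rm(a)]
\item Let $L=D_t+AD_x+B$ and $q\ge1$. Suppose that
\[
|(A-\theta)^{-1}|\le C+C\dist(\theta,\operatorname{spec}A)^{-q}
\]
for real $\theta$. Then $\iota\le q$ for every $B$. In particular, uniformly diagonalisable systems are well-posed in $\gamma^s$ for every $s>1$.
\item Let $L$ have scalar principal symbol $\prod_{i=1}^d(\tau+\lambda_i\eta)$, and let these $d$ roots satisfy \eqref{KS}. Let $\Lambda_k$ be the product of the $k$ largest $|\lambda_i|$, with $\Lambda_0=1$. If $|A_{jk}|\le C\Lambda_k$ for $j+k<d$, then \eqref{CP} is well-posed in $\gamma^s$ for every $s>1$.
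\end{enumerate}
\end{corollary}

For uniformly diagonalisable systems in any dimension, Kajitani \cite{Ka2} obtained $s<2$. In one space dimension, the Levi conditions that \cite{GJ} imposes on the reduced system give $|A_{jk}|\le C\Lambda_{d-1-j}$, which implies the bound in (b). Thus (b) is the counterpart of that result for coefficients depending on $(t,x)$.

Theorem \ref{main} is proved in five steps.
\begin{enumerate}[{\quad Step~}1.]
\item An inverse of $L$ with polynomially small error on a box is improved to one with exponentially small error. The Levi condition provides such inverses away from the characteristic directions.
\item We estimate the growth of a wave packet over a short time, in a thin tube that follows a cluster of roots.
\item We follow a packet backwards in time, passing to a thinner tube whenever possible. The total number of steps is a small power of the frequency. A maximum principle then gives (i).
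\item If the Levi condition fails, we pass to a limit along a sequence of arcs and derive scalar equations from the system. One of their Newton polygons has an edge corresponding to roots $\tau\sim c\eta^\varkappa$ with $0<\varkappa<1$.
\item Such an edge carries a non-real root, from which we construct an approximate solution that gives (ii).
\end{enumerate}

Several classical ideas are used. The iteration in Step 1 is modelled on the proof of analytic elliptic regularity in \cite[\S8.6]{Ho}. Step 2 uses a complex time frequency, as in \cite{B2}. Newton polygons and rescaling are used for necessary conditions in \cite{Sv,IP}. The limit in Step 4 is taken in Robinson's field \cite{LR}, and the growth estimates there are analogous to those for $p$-adic differential equations \cite{Ke}.

Sections \ref{sec:prelim} and \ref{sec:ell} contain Step 1. Section \ref{sec:prop} proves the propagation estimate of Steps 2 and 3, and Section \ref{sec:growth} contains Step 4. The theorems are proved in Section \ref{sec:final}, which ends with an example.

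\section{The formal parametrix and local inverses}\label{sec:prelim}

Most objects below depend on a parameter $\xi$, and statements are meant for large $\xi$. The constants $c,C>0$ and the words \emph{bounded} and \emph{comparable} refer to bounds independent of $\xi$. \emph{Moderate} means $O(\xi^C)$. The pairing $\pair uv$ is the bilinear integral over $\R^2$, and $\tL$ is the transpose of $L$.

Fix $\chi\in\gamma^{1+}(\R)$ with $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. If $F$ lies in a bounded subset of $\gamma^{1+}$, then for every $c>0$
\begin{equation}\label{gev}
|\partial^\nu F|\le C(|\nu|\xi^c)^{|\nu|}\qquad\text{for moderate }|\nu| .
\end{equation}
If $\phi$ is a real polynomial of bounded degree, Cauchy's inequality gives, on an interval $I$,
\begin{equation}\label{phase}
|D_t^je^{i\phi}|\le\big(C\max_I|\phi'|+Cj/|I|\big)^j .
\end{equation}

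We use two theorems of Bronshtein. For (a) see \cite{B1}, and for (b) see \cite{B2,Ka1,CR}. Systems of order $d$ reduce to first order systems by taking the derivatives of order less than $d$ as unknowns.

\begin{theorem}\label{bron}
\leavevmode
\begin{enumerate}[\rm(a)]
\item The speeds $\lambda_i$ are locally Lipschitz on $[0,T]\times\R$.
\item If $\sigma>1$ is close enough to $1$, then \eqref{CP} with data in $\gamma^\sigma$ has a solution in $\gamma^\sigma([0,T]\times\R)$, and supports propagate with finite speed.
\end{enumerate}
\end{theorem}

Part (b) also applies to $\tL$ with time reversed. By Holmgren's duality argument, a $C^d$ solution of \eqref{CP} vanishes for $t\le t'$ if all $u_j=0$ and $f=0$ for $t\le t'$. In particular, solutions are unique.

\subsection{The formal parametrix}

Given a curve $g$, we use the coordinates $(t,y)$ and put
\[
\theta_i(t,y)=\lambda_i(t,g(t)+y)-g'(t),\qquad p(t,y,\theta)=\prod_{i=1}^r(\theta_i(t,y)-\theta).
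\]
For an operator $P$ and $\zeta=(\tau,\eta)$, write $P(\zeta)=e^{-i(\tau t+\eta y)}Pe^{i(\tau t+\eta y)}$. Then $L(\zeta)=\sum_{j=0}^dL_j(\zeta)$, where $L_j$ has order at most $j$ and is homogeneous of degree $d-j$ in $\zeta$.

Where the matrix $L_0$ is invertible, $L(\zeta)$ has a two-sided formal inverse $\sum_kE_k(\zeta)$. Here $E_k$ is a differential operator, homogeneous of degree $-d-k$ in $\zeta$. Put $e_k(t,y,\zeta)=E_k(\zeta)\Id$. Translation in $\zeta$ is conjugation by an exponential, so
\begin{equation}\label{Ek}
E_k=\sum_{|\nu|\le k}\frac1{\nu!}\big(\partial_\zeta^\nu e_{k-|\nu|}\big)D^\nu .
\end{equation}
We write $e_k(t,y,\theta)$ for the value at $\zeta=(-\theta,1)$. For real $\theta$, the matrix $e_k(t',y',\theta)$ is the one in \eqref{ek} for the curve $g(t)+y'+\theta(t-t')$, taken on that curve at $t=t'$.

By induction, $P_k=p^{2k+1}e_k$ is a polynomial in $\theta$ of degree at most $r(2k+1)$. Its coefficients are polynomials in the derivatives of the $A_{jk}$ and of $g'$, with at most $k$ derivatives in total falling on $g'$. Hence on every arc of class $n$
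\begin{equation}\label{crude}
|e_k|\le C|I|^{-k}\beta^{-r(2k+1)}\le C_{n,k}\,h^{-r(2k+1)} .
\end{equation}

\subsection{Inverses on boxes}

Derivatives of a function on a box are measured after rescaling the box to a cube. We call the function \emph{almost polynomial} if, for every $N$, it is within $O(\xi^{-N})$ in $C^N$ of a polynomial of bounded degree and moderate size. This property is preserved by sums, products and derivatives. All norms on polynomials of bounded degree are equivalent. Therefore, if $F$ is almost polynomial on $B$ and $B'\subset B$ is a box with comparable sides, then
\begin{equation}\label{markov}
\|F\|_{C^k(B)}\le C_{k,N}\Big(\sup_{B'}|F|+\xi^{-N}\Big).
\end{equation}

All our curves are real polynomials of bounded degree, with $|g|+|g'|$ bounded on the interval considered. All boxes in $(t,y)$ lie over that interval, have bounded centres, and have sides between $\xi^{-C}$ and $\xi^{-c}$. On such a box the coefficients of $L$ are almost polynomial, by Taylor's formula. They are also moderate multiples of functions in a bounded subset of $\gamma^{1+}$.

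Let $B$ have half-sides $\ell$ and $w$, let $\nabla=(\ell D_t,wD_y)$, and let $\Omega\ge\xi^c$ be moderate. For $P=\sum c_\nu\nabla^\nu$ put
\[
\|P\|=\sum\Omega^{|\nu|}\sup_B|c_\nu| .
\]

\begin{definition}\label{inv}
$P$ is \emph{invertible on $(B,\Omega)$} if there is $C_0$ with the following property. For every $N$ there is a differential operator $E$ of bounded order, with polynomial coefficients of bounded degree, such that $\|E\|=O(\xi^{C_0})$ and $\|PE-\Id\|=O(\xi^{-N})$.
\end{definition}

\begin{remark}\label{neumann}
For almost polynomial coefficients the norm is submultiplicative up to constants and errors $O(\xi^{-N})$, by \eqref{markov}. Suppose that $P$ has such coefficients and that $\|P-z\|\le\xi^{-c}|z|$, where $z\in\C$ and $z^{\pm1}$ are moderate. A finite Neumann series shows that $P$ is invertible, with $\|zE-\Id\|=O(\xi^{-c})$.
\end{remark}

\begin{lemma}\label{upgrade}
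Let $\zeta$ be moderate, let $\tL(\zeta)$ be invertible on $(B,\Omega)$, and let $1\le J\le\Omega\xi^{-c}$. Let the vector function $a$ lie, after rescaling, in a bounded subset of $\gamma^{1+}$. Then there is $b$ with $\supp b\subset\supp a$ such that, on $B$,
\[
|\tL(\zeta)b-a|\le e^{-J},\qquad |\nabla^\nu b|\le\xi^C\Omega^{|\nu|}\quad(|\nu|\le2J).
\]
Given $N\ge6$ and the corresponding $E$, we can also arrange that $\nabla^\nu(b-Ea)=O(\xi^{C_0-N/2})\Omega^{|\nu|}$.
\end{lemma}

\begin{proof}
Let $S=\Id-\tL(\zeta)E=\sum c_\mu(\nabla/\Omega)^\mu$, and let $n$ bound the orders of $S$ and $E$. Put
\[
|a|_j=\max_{|\nu|\le j}\Omega^{-|\nu|}\sup_B|\nabla^\nu a|,\qquad j\le CJ .
\]
By \eqref{gev}, $|a|_j$ is bounded. Each $c_\mu$ is $O(\xi^{-N})$ and is a moderate multiple of a function in a bounded subset of $\gamma^{1+}$. By interpolation, each fixed derivative of $c_\mu$ is $O(\xi^{-N/2})$. Leibniz' rule gives
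\[
|c_\mu v|_j\le|v|_j\sum_{|\nu|\le j}\frac{j^{|\nu|}}{\nu!\,\Omega^{|\nu|}}\sup_B|\nabla^\nu c_\mu| .
\]
By \eqref{gev}, the term of index $\nu$ is also at most $\xi^{C-c|\nu|/2}$. The sum is therefore $O(\xi^{-N/2})$, and $|Sv|_j\le C\xi^{-N/2}|v|_{j+n}$. Similarly $|Ev|_j\le C\xi^{C_0}|v|_{j+n}$. The function $b=E\sum_{0\le k\le J}S^ka$ has the required properties.
\end{proof}

Whenever we integrate $b$ with respect to $\zeta$, the operator $E$ will depend continuously on $\zeta$, and hence so will $b$.

\section{Inversion away from the characteristics}\label{sec:ell}

In this section and the next, $1<s<s^*$. Choose $\alpha$ with $\iota<\alpha<s/(s-1)$ and $\kappa$ with $1-1/\alpha<\kappa<1/s$. Put
\[
K=\xi^\kappa,\qquad\rho=\xi^\eps,\qquad\rho_1=\rho^{200r^3},\qquad\rho_2=\rho_1^{50r},
\]
where $\eps>0$ is so small that
\begin{equation}\label{eps}
\rho_2^{10\alpha}\le\min\big(\xi^{1/s-\kappa},\ \xi^{\alpha\kappa-\alpha+1},\ K\big).
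\end{equation}

\begin{definition}
A \emph{tube} consists of an interval $I=[t_0-\delta,t_0+\delta]\subset[0,T]$ with $\delta\le\rho_2^{-2}$, a curve $g$ on $I$, and a number $0<\beta\le\rho_1^3$, such that $\prod_i(\beta+|\theta_i(t,0)|)$ is comparable on $I$ to a constant $\Pi$. We put $w_0=\beta\delta^{1/2}$. The \emph{core} of the tube is the set $|t-t_0|\le\delta/2$, $|y|\le w_0/2$.
\end{definition}

By Theorem \ref{bron}(a),
\begin{equation}\label{freeze}
|\theta_i(t,y)-\theta_i(t,0)|\le C\beta/\rho_2,\qquad|y|\le w_0 .
\end{equation}

\begin{proposition}\label{levi}
Let $(t_1,y_1)$ lie in the core of a tube, and let $\rho\le R\le\rho_1^6$. Let $\theta\in\C$ and $\eta\in\R$ satisfy
\[
|\theta|\le\beta R,\qquad\min_i|\theta-\theta_i(t_1,y_1)|\ge\beta/R,\qquad K/(\beta\delta)\le|\eta|\le C\xi .
\]
Let $B$ be the box with centre $(t_1,y_1)$ and half-sides $\ell,w$, and suppose that
\[
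\ell\le R^{-6r}\delta,\qquad w\le R^{-6r}w_0,\qquad\Omega\le R^{-6r}|\eta|\min(\beta\ell,w).
\]
Then $L(\zeta)$ and $\tL(\zeta)$, with $\zeta=(-\theta\eta,\eta)$, are invertible on $(B,\Omega)$.
\end{proposition}

\begin{proof}
Put $\beta_1=\min(\beta,1)$ and $h=\beta_1\delta$. On the real box
\[
B_1=I\times[-w_0,w_0]\times[-\beta_1,\beta_1]
\]
in the variables $(t,y,\theta')$, the product $\prod_i(\beta_1+|\theta_i|)$ is comparable to a constant $\Pi_1\le\Pi$. Thus $|p|\le C\Pi_1$ on $B_1$.

Choose a real $\theta'$ with $|\theta'|\le\beta_1/2$ at distance at least $c\beta_1$ from all $\theta_i(t_0,0)$. At $(t_0,0,\theta')$ we have $|p|\ge c\Pi_1$. By \eqref{markov}, this remains true on a box $B_1'\subset B_1$ with comparable sides. On $B_1'$ every factor $|\theta_i-\theta'|$ is then comparable to $\beta_1+|\theta_i|$. Since $\beta_1\delta\ll w_0$, the curves associated with the points of the middle half of $B_1'$ are arcs of bounded class, with margin $c\beta_1$ and length $c\delta$. Condition $(\mathrm L_\alpha)$ bounds $P_k$ at these points, and \eqref{markov} gives
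\[
\|P_k\|_{C^j(B_1)}\le C_{j,k}\,\Pi^{2k+1}h^{-\alpha k-N}.
\]
As $P_k$ is a polynomial in $\theta'$, this bound extends to complex $|\theta'|\le2\beta R$ at the cost of a factor $C_k(\beta R/\beta_1)^{r(2k+1)}$.

Next, $|\theta-\theta_i|\ge cR^{-2}(\beta+|\theta_i|)$ at $(t_1,y_1)$, so $|p(t_1,y_1,\theta)|\ge cR^{-2r}\Pi$. For $|\theta'|\le2\beta R$, the derivatives of $p$ in the variables $(t/\delta,y/w_0,\theta'/\beta)$ are $O(R^r\Pi)$. Hence $|p|\ge cR^{-2r}\Pi$ within distance $R^{-3r-1}$ of $(t_1,y_1,\theta)$ in these variables. In this neighbourhood
\[
|\eta|^{-k}|e_k(t,y,\theta')|\le C_k\,\xi^{C_1}\big(\rho_2h^{-\alpha}|\eta|^{-1}\big)^k\le C_k\,\xi^{C_1}R^{-k},
\]
where $C_1$ does not depend on $k$. The last inequality uses $h|\eta|\ge K\rho_1^{-3}$, $|\eta|\le C\xi$ and \eqref{eps}. Each derivative in the above variables multiplies this bound by at most $CR^{3r+1}$.

By homogeneity, $\partial_\tau$ therefore costs $R^{3r+1}/(\beta|\eta|)$ and $\partial_\eta$ costs $R^{3r+2}/|\eta|$. Formula \eqref{Ek} and the assumption on $\Omega$ now give $\|E_k\|\le C_k\xi^{C_2}R^{-k}$, with $C_2$ independent of $k$. The derivatives of the coefficients obey the same bound. For large $n$, the sum $\sum_{k<n}E_k$ is thus a right and left inverse of $L(\zeta)$ up to any prescribed power of $\xi$.

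The sides of $B$ are smaller than those of the above neighbourhood by a factor of at least $R$. We may therefore replace the coefficients by Taylor polynomials of bounded degree. Finally, the transpose of a left inverse of $L(-\zeta)$ is a right inverse of $\tL(\zeta)$.
\end{proof}

\section{Propagation estimate}\label{sec:prop}

Fix a real frequency $\eta_0$ with $1\le|\eta_0|\le C\xi$, and put
\begin{gather*}
H=K\rho_1,\qquad J=\lfloor H\rho\rfloor,\qquad K_0=K\rho_1^{-4},\qquad R_0=\rho^{13r^2},\\
w=H\rho_1^5/|\eta_0|,\qquad\Delta=H\rho^2/w=\rho^2\rho_1^{-5}|\eta_0| .
\end{gather*}
With a tube we associate the time scale $\ell=H/(\beta|\eta_0|)$. The tube is \emph{isolated} if $\delta\ge\rho_1\ell$ and
\begin{equation}\label{gap}
|\theta_i(t,0)|\notin(\rho^{-5}\beta,\rho^5\beta)\qquad(t\in I,\ 1\le i\le r).
\end{equation}
For an isolated tube,
\begin{equation}\label{thin}
\beta\ge\xi^{-1},\qquad w=\rho_1^5\beta\ell\le\rho_1^4w_0/\rho_2 .
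\end{equation}

A \emph{packet} along $g$, of length $\ell^*$, centre $(t_1,y_1)$, frequency $\eta$ and real slope $\theta$, is the function
\[
\varphi=\chi\Big(\frac{t-t_1}{\ell^*}\Big)\chi\Big(\frac{y-y_1}w\Big)e^{i\eta(y-\theta t)} .
\]
The packets that occur will have $\frac12\le\eta/\eta_0\le2$. A packet \emph{belongs to} the tube if $\ell^*=\ell$, its centre is in the core, and $|\theta|\le\beta$.

Throughout this section the tube is isolated, and $u$ is a smooth function with
\begin{equation}\label{norm}
|u|\le1,\qquad|Lu|\le e^{-K}\qquad\text{on }I\times\R .
\end{equation}
The \emph{size} of a packet is $|\pair u\varphi|$. The packet is \emph{large} if its size is at least $e^{-K/2}$.

\begin{proposition}\label{prop}
Let $\varphi$ belong to the tube, with centre $(t_0,0)$, with $\frac23\le\eta/\eta_0\le\frac32$, and with size at least $e^{-K/4}$. Then
\[
\sup_{t_0-\delta\le t\le t_0-\delta/5}|u|\ge e^{-K/\rho_1}|\pair u\varphi| .
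\]
\end{proposition}

\subsection{Two lemmas on packets}

\begin{lemma}\label{ell}
Consider a large packet along $g$, centred in the core, with $\ell\le\ell^*\le R_0\ell$ and $|\theta|\le\rho^3\beta$. Then $|\theta-\theta_i(t_1,y_1)|\le\beta/R_0$ for some $i$. In particular, if $\ell^*=\ell$, the packet belongs to the tube.
\end{lemma}

\begin{proof}
Otherwise Proposition \ref{levi} applies on the box carrying the packet, with $R=R_0$ and $\Omega=K\rho^2$. Apply Lemma \ref{upgrade} with $K\rho$ in place of $J$. For each unit vector $\mathbf e$ it gives a moderate $v$, supported in the box, with $|\tL v-\varphi\mathbf e|\le e^{-K}$. By \eqref{norm}, the size of the packet is at most $\xi^Ce^{-K}$, a contradiction. The last assertion follows from \eqref{gap} and \eqref{freeze}.
\end{proof}

\begin{lemma}\label{expand}
Let $F$ be supported in the core, let $\ell\le\ell^*\le R_0\ell$, and let $\mu\ge\rho^2H/\ell^*$ be moderate. Suppose that
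\begin{equation}\label{class}
|D_t^jF|\le e^{J/2}(C\mu)^j,\qquad|(D_y-\eta)^jF|\le e^{J/2}(C\Delta)^j\qquad(j\le J).
\end{equation}
Then there is a packet $\varphi'$ along $g$ of length $\ell^*$, whose support meets that of $F$, such that $|\eta'-\eta|\le C\Delta$, $|\theta'\eta'|\le C\mu$ and
\[
|\pair uF|\le\xi^C\sup|F|\;|\pair u{\varphi'}|+e^{-K}.
\]
Suppose moreover that $F=Pv$, where $P$ has bounded order and its coefficients have moderate derivatives. Then $\sup|F|$ can be replaced by the supremum of $|v|$ on the support of these coefficients.
\end{lemma}

\begin{proof}
Use a $\gamma^{1+}$ partition of unity to split $F$ into a moderate number of pieces, supported in boxes with half-sides $\ell^*/2$ and $w/2$. By \eqref{gev}, the pieces satisfy \eqref{class} with larger constants. Write each piece by Fourier inversion and multiply by the cut-off of the doubled box. This represents the piece as an integral of packets.

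If $C'$ is large, the frequencies with $|\tau|>C'\mu$ or $|\eta'-\eta|>C'\Delta$ contribute at most $e^{-J}$, by \eqref{class} with $j=J$. At the other frequencies the Fourier transform is at most $\sup|F|$. If $F=Pv$, we integrate by parts instead.
\end{proof}

\subsection{The short step}

\begin{lemma}\label{short}
Let $\varphi$ be a large packet belonging to the tube, with $|t_1-t_0|\le\delta/3$ and $|y_1|\le w_0/3$. There is a packet $\varphi'$ along $g$ of length $\ell$ such that $|\pair u{\varphi'}|\ge e^{-K_0}|\pair u\varphi|$ and
\[
4\ell\le t_1-t_1'\le7\ell,\quad|y_1'-y_1|\le2w,\quad|\eta'-\eta|\le C\Delta,\quad|\theta'|\le\rho^3\beta .
\]
\end{lemma}

\begin{proof}
Translate so that $t_1=y_1=0$, and choose a unit vector $\mathbf e$ with $|\pair u{\varphi\mathbf e}|=|\pair u\varphi|$. We first solve $\tL v\approx\varphi\mathbf e$ backwards with a crude bound on $v$, and then improve the bound.

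\emph{Construction of $v$.} Let $\mu=2\beta|\eta|$, so that $H\le\mu\ell\le4H$. Let $\Gamma$ be the upper semicircle from $-\mu$ to $\mu$. For $\tau\in\Gamma$, condition \eqref{gap} allows us to apply Proposition \ref{levi} with $R=\rho$, half-sides $\rho^{6r+3}\ell$ and $w$, and $\Omega=H\rho^2$. Let $b_\tau$ be given by Lemma \ref{upgrade} for $a=\chi(y/w)\mathbf e$. Put $k(t)=\chi(t/\ell)e^{-i\eta\theta t}$ and
\[
v=\frac1{2\pi}\int_\Gamma\widehat k(\tau)\,e^{i(\tau t+\eta y)}b_\tau\,d\tau .
\]
Since $\chi\in\gamma^{1+}$ and $|\eta\theta|\le\mu/2$, we have for $|\tau|\ge\mu$ and every $\sigma>1$
\[
|\widehat k(\tau)|\le C\exp\big(\ell|\ima\tau|-(\ell|\tau|)^{1/\sigma}\big).
\]
Take $\sigma$ with $H^{1/\sigma}\ge K\rho$. In the main term of $\tL v$ we deform $\Gamma$ to $[-\mu,\mu]$. This gives, for $|t|\le9\ell$,
\begin{gather}
\tL v=\varphi\mathbf e+O(e^{-2K}),\qquad\partial^\nu v=O(e^{-2K})\quad(t\ge\ell,\ |\nu|\le d),\label{v1}\\
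|D_t^j(D_y-\eta)^lv|\le e^{CH}(2\mu)^j\Delta^l\qquad(j+l\le2J).\label{v2}
\end{gather}

\emph{Improvement of the bound.} We claim that
\begin{equation}\label{v3}
|v|\le e^{K_0/2}\qquad(-6\ell\le t\le2\ell).
\end{equation}
Let
\[
\psi(t)=\frac{K_0}{20}\Big(2-\frac t\ell+\xi^{-6-t/\ell}\Big),\qquad M=\max_{-8\ell\le t\le2\ell}e^{-\psi}|v| .
\]
Since $\psi\le9K_0/20$ on $[-6\ell,2\ell]$, it is enough to show that $M$ is moderate. Assume $M\ge1$, and let the maximum be attained at time $t_*$. By \eqref{v1} and \eqref{v2}, $t_*\le\ell$ and $\psi(t_*)\le CH$. Hence $t_*\ge-7\ell$, and $\omega=-\psi'(t_*)$ satisfies
\[
K_0/20\le\omega\ell\le CH\log\xi .
\]

On the complex disc $|t-t_*|\le2\ell/\log\xi$ we have $|\psi|\le CH$. Thus
\[
V=\chi\big((t-t_*)\ell^{-1}\log\xi\big)e^{-\psi}v
\]
satisfies \eqref{class} with $\rho^2H/\ell$ in place of $\mu$. Also $|V|\le M$. Kolmogorov's inequality $\|F^{(j)}\|_\infty\le2\|F\|_\infty^{1-j/J}\|F^{(J)}\|_\infty^{j/J}$ on $\R$ gives, for each fixed $j$,
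\[
|D_t^jV|\le C_jM(\rho^2H/\ell)^j,\qquad|(D_y-\eta)^jV|\le C_jM\Delta^j .
\]
Put $\ell_2=\ell H^{-2/3}$. For $|t-t_*|\le\ell_2$, the function $\psi(t)-\psi(t_*)+\omega(t-t_*)$ has bounded derivatives of every order in $t/\ell_2$, including order zero. The same estimates therefore hold for
\[
W=\chi\big((t-t_*)/\ell_2\big)e^{-\psi(t_*)+\omega(t-t_*)}v .
\]
Since $\sup|W|\ge M$, Fourier inversion gives a frequency $(\tau,\eta')$ with
\[
|\tau|\le\rho^3H/\ell,\qquad|\eta'-\eta|\le\rho\Delta,\qquad|\widehat W(\tau,\eta')|\ge\xi^{-C_3}M .
\]

Up to a constant factor, $\widehat W(\tau,\eta')$ is the integral of $v$ against a function with amplitude $\chi((t-t_*)/\ell_2)\chi(y/2w)$ and frequency $\zeta=(-\tau-i\omega,-\eta')$. The corresponding slope has modulus at most $C\rho^3\beta$ and imaginary part of modulus at least $c\rho_1^{-5}\beta$. The $\theta_i$ are real. Hence Proposition \ref{levi} applies to $L(\zeta)$, with $R=\rho_1^6$, half-sides $\ell_2$ and $2w$, and $\Omega=\rho$.

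Write the amplitude $a$, multiplied by a unit vector, as $L(\zeta)Ea+O(\xi^{-N})$, and integrate by parts. As $\tL v$ is bounded and $\psi\ge0$, we obtain
\[
|\widehat W(\tau,\eta')|\le\xi^C+C\xi^{-N}M .
\]
Taking $N>C_3$ shows that $M$ is moderate. This proves \eqref{v3}.

\emph{The new packet.} Let $\chi_1(t)$ be a $\gamma^{1+}$ cut-off at scale $\ell$, equal to $1$ on $[-5\ell,\ell]$ and supported in $[-6\ell,2\ell]$. Let $F$ be the part of $[\tL,\chi_1]v$ in $t\le-5\ell$. From $\pair{Lu}{\chi_1v}=\pair u{\tL(\chi_1v)}$, together with \eqref{norm}, \eqref{v1} and \eqref{v3}, we get
\[
|\pair u\varphi|\le|\pair uF|+e^{-2K/3}.
\]
By \eqref{v2}, Lemma \ref{expand} applies to $F$ with $\ell^*=\ell$ and with $\rho^2H/\ell$ in place of $\mu$. Its last assertion and \eqref{v3} complete the proof.
\end{proof}

\subsection{Approximation of the roots}

Put $\rho_0=\xi^{\eps^2/4}$.

\begin{lemma}\label{roots}
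For each isolated tube there is a set $Z\subset\C$ of bounded cardinality with the following property. Let $|t_1-t_0|\le\delta/3$, and suppose that
\[
D(t_1)=\min\big(\delta/4,\dist(t_1,Z)\big)>0 .
\]
There are real polynomials $\pi_1,\dots,\pi_r$ of degree at most $16/\eps^2$ such that, for $|t-t_1|\le2D(t_1)/\rho_0$:
\begin{enumerate}[\rm(a)]
\item at each $t$, after a permutation, $\lambda_i(t,g(t))=\pi_i(t)+O(\xi^{-3})$;
\item each function $|\pi_i-\pi_j|+\xi^{-2}$ varies by at most a factor $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate $\prod_i(\lambda-\lambda_i(t,g(t)))$ on $I$, coefficientwise within $\xi^{-3r}$, by a monic polynomial in $\lambda$ whose coefficients are polynomials in $t$ of bounded degree. After adding a very small constant, its discriminant does not vanish identically. Let $Z$ be the zero set of the discriminant.

On the disc $|t-t_1|<D(t_1)$, the roots $\widetilde\lambda_i$ of the approximating polynomial are bounded, holomorphic and distinct. At real points they match the numbers $\lambda_i(t,g(t))$ within $O(\xi^{-3})$, because roots are H\"older continuous of exponent $1/r$ in the coefficients. Let $\pi_i$ be the real part of the Taylor polynomial of $\widetilde\lambda_i$ of degree $\lfloor16/\eps^2\rfloor$. This gives (a).

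For (b), apply Harnack's inequality to the positive harmonic function $\log(C/|\widetilde\lambda_i-\widetilde\lambda_j|)$. On the smaller disc it varies by a factor $1+O(1/\rho_0)$. So either $|\widetilde\lambda_i-\widetilde\lambda_j|\le\xi^{-3}$ throughout that disc, or it is constant there up to a factor $1+o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

A \emph{move} replaces a large packet by one whose size is at least $e^{-K_0}$ times as great, and whose frequency differs by at most $C\Delta$. We prove the following claim.

\smallskip
\emph{Start from a packet that belongs to an isolated tube, with $|t_1-t_0|\le C\ell$ and $|y_1|\le Cw$. A finite number $n$ of moves leads to a packet belonging to the same tube, with $t_0-\delta/3\le t_1\le t_0-\delta/4$. Along the way $|y_1|\le C(\beta\delta+nw)$.}
\smallskip

We shall check that the whole construction, started from the packet in the proposition, takes at most $\rho_1^3$ moves. Within this number of moves all packets remain large and $\frac12\le\eta/\eta_0\le2$. By \eqref{thin}, also $|y_1|\le w_0/3$ in each tube. The claim then proves the proposition, since $\rho_1^3K_0=K/\rho_1$ and packets have $L^1$ norm at most $1$.

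We argue by induction, assuming the claim for tubes whose parameter $\beta$ is smaller by a factor of at least $\rho^{13}$. Since $\xi^{-1}\le\beta\le\xi$, there are at most $1/\eps$ levels, and all constants remain bounded.

Let the current packet have centre $(t_1,y_1)$ with $t_1>t_0-\delta/4$. If $D(t_1)\le\rho_1^2\ell$, we make the short step of Lemma \ref{short}. The new packet belongs to the tube by Lemma \ref{ell}.

If $D(t_1)>\rho_1^2\ell$, we make a \emph{long step}. Let $\pi_i$ be given by Lemma \ref{roots}. There are fewer than $r^2$ differences $|\pi_i(t_1)-\pi_j(t_1)|$ with $i<j$. We can therefore choose $\beta'=\beta\rho^{-13l}$, with $1\le l\le r^2$, so that none of them lies in $[\rho^{-6}\beta',\rho^6\beta']$. Put
\[
\delta'=D(t_1)/\rho_0,\qquad\ell'=\ell\beta/\beta' .
\]
Then $\ell'\le R_0\ell$, $\delta'\ge\rho_1\ell'$ and $\beta\ell'\le w$. The long step has four parts.

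(1) Apply Lemma \ref{expand} to the current packet, with $\ell^*=\ell'$ and $\mu=\rho^2H/\ell$. This is a move to a packet $\varphi_1$ of length $\ell'$, with centre $(t_2,y_2)$ and slope $|\theta|\le\rho^3\beta$. By Lemma \ref{ell} and \eqref{freeze}, there is $i$ with
\[
|g'(t_2)+\theta-\pi_i(t_2)|\le2\beta' .
\]
By \eqref{gap} and continuity, $|\pi_i-g'|\le\beta$ for $|t-t_2|\le\delta'$.

(2) Define $\widetilde g$ by $\widetilde g'=\pi_i$ and $\widetilde g(t_2)=g(t_2)+y_2$. For $|t-t_2|\le\delta'$ we have $|\widetilde g-g|\le w_0$. So the relative speeds along $\widetilde g$ are the numbers $\pi_j-\pi_i+O(\beta/\rho_2)$. By Lemma \ref{roots}(b) and the choice of $\beta'$, the data $[t_2-\delta',t_2+\delta']$, $\widetilde g$, $\beta'$ form an isolated tube.

(3) On the support of $\varphi_1$, the polynomial $\pi_i-g'$ varies by at most $C\beta\ell'/\delta'\le\beta'$. In the coordinates of $\widetilde g$, the $t$-derivative of the phase of $\varphi_1$ is thus at most $3\beta'|\eta|$. Since $\beta\ell'\le w$, the amplitude lies in a bounded subset of $\gamma^{1+}$ at the scale $(\ell',w)$. By \eqref{gev} and \eqref{phase}, Lemma \ref{expand} applies in the new tube with $\mu=\rho^2H/\ell'$. By Lemma \ref{ell}, it gives a move to a packet belonging to the new tube. We apply the induction hypothesis to this packet.

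(4) In the coordinates of $g$, the phase of the resulting packet has $t$-derivative at most $2\beta|\eta|$. Lemma \ref{expand}, with $\ell^*=\ell$ and $\mu=\rho^2H/\ell$, and Lemma \ref{ell} give a move to a packet belonging to the original tube.

A long step decreases $t_1$ by an amount between $\delta'/5$ and $\delta'/2$. If it contains $n'$ moves, it changes $y_1$ by at most $C(\beta\delta'+n'w)$. This gives the assertions of the claim about the centres.

It remains to count the moves. The set where $D\le\rho_1^2\ell$ is covered by boundedly many intervals of length $C\rho_1^2\ell$, so there are at most $C\rho_1^2$ short steps. Since $D$ is $1$-Lipschitz, the number of long steps is at most
\[
C\rho_0\int_I\frac{dt}{\max(D(t),\ell)}\le C\rho_0\log\xi .
\]
The total number of moves, over all levels, is therefore at most
\[
C\rho_1^2\,(C\rho_0\log\xi)^{1/\eps}\le\rho_1^2\rho\le\rho_1^3 .
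\]
This completes the proof. \qed

\section{Estimates for the formal parametrix}\label{sec:growth}

We now drop the assumptions and the parameters of Sections \ref{sec:ell} and \ref{sec:prop}. Consider a sequence of arcs $(g,I,\beta)$ of a fixed class and of points $t_0\in I$, with $h\to0$ and $|I|\le h^c$. We call this a \emph{shrinking sequence}. We suppress its index and put $\xi=1/h$.

\subsection{Degrees}

Fix a free ultrafilter on the index set. For a moderate sequence $z$ of complex numbers, let $\deg z$ be the limit of $\log|z|/\log\xi$ along the ultrafilter. The moderate sequences, modulo those of degree $-\infty$, form a field $\mathbb F$ in which
\[
\deg zz'=\deg z+\deg z',\qquad\deg(z+z')\le\max(\deg z,\deg z').
\]
Put $\vartheta=-\deg|I|\in(0,1]$, so that $\deg\beta=\vartheta-1$.

Let $\mathcal O$ be the integral domain of formal series $\sum c_{ij}(t-t_0)^iy^j$ over $\mathbb F$ with $\deg c_{ij}-\vartheta(i+j)\to-\infty$. For $\ww\ge\vartheta$ and $\bb\ge0$, define on $\mathcal O[\theta]$
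\[
\deg_{\ww,\bb}\sum c_{ijl}(t-t_0)^iy^j\theta^l=\max\big(\deg c_{ijl}-i\vartheta-j\ww-l\bb\big).
\]
By Gauss' lemma this degree is additive on products, so it extends to fractions. The derivations $\partial_t$, $\partial_y$, $\partial_\theta$ raise it by at most $\vartheta$, $\ww$, $\bb$ respectively. The degree of a matrix is the largest degree of its entries.

By Taylor's formula, the Taylor series at $(t_0,0)$ of the coefficients of $L$ belong to $\mathcal O$. Their truncations approximate these coefficients on $I\times\{|y|\le h^\vartheta\}$ to any power of $h$. If $F$ is one of $p$, $P_k$, or any other polynomial in $\theta$ and the derivatives of these coefficients, it follows from \eqref{markov} that
\begin{equation}\label{sup}
\deg_{\ww,\bb}F=\deg\,\sup\big\{|F|:t\in I,\ |y|\le h^\ww,\ |\theta|\le h^\bb\big\}.
\end{equation}
The box may be replaced by a sub-box whose sides are smaller by factors of degree $0$.

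\begin{remark}\label{transfer}
Let $(\ww,\bb)=(1,1-\vartheta)$. By Theorem \ref{bron}(a), $|p|$ is comparable to a constant on the real box $t\in I$, $|y|\le ch$, $|\theta|\le c\beta$. The curve associated with any point of this box is an arc of bounded class over $I$, with margin $\beta/2$. By \eqref{sup}, the degree of a fraction $F/p^j$ is the degree of its supremum over this box, or over a comparable sub-box. In particular, a bound valid along all arcs gives the same bound for the degree.
\end{remark}

The growth of the parametrix is measured by
\[
\Phi(\ww,\bb)=\limsup_{k\to\infty}\frac1k\deg_{\ww,\bb}e_k .
\]
Recall that $e_k=P_k/p^{2k+1}$. The degree of $P_k$ does not decrease when $\ww$ or $\bb$ decreases. By \eqref{sup} and Theorem \ref{bron}(a), the degree of $p$ does not depend on $\ww\ge\bb+\vartheta$. It is also $r$-Lipschitz in $\bb$. Hence
\begin{align}
\Phi(\ww,\bb)&\le\Phi(\bb+\vartheta,\bb)&&(\ww\ge\bb+\vartheta),\label{mono}\\
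\Phi(\ww,\bb)&\ge\Phi(\ww,\bb')-2r(\bb'-\bb)&&(\bb\le\bb').\label{lip}
\end{align}

\subsection{Reduction to scalar equations}

The next lemma replaces the cofactor reduction of \cite{DS,GJ}. It leaves no coupling in the lower order terms. Let $\mathcal W=\mathcal O[D_t,D_y]$, and let $\mathbf e_i$ be the $i$-th row of the identity matrix.

\begin{lemma}\label{reduce}
For each $i\le m$ there are $Q_i\in\mathcal W\setminus\{0\}$ and a row $R_i\in\mathcal W^m$ with
\begin{equation}\label{RL}
R_iL=Q_i\mathbf e_i .
\end{equation}
Either of the following can be arranged:
\begin{enumerate}[\rm(a)]
\item the order of $Q_i$ is at most a number $n_0$ depending only on $m$ and $d$;
\item $R_iS_i=G_i$ for a column $S_i\in\mathcal W^m$ and some $G_i\in\mathcal O[D_y]\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over the fraction field of $\mathcal O$, the rows $R$ of order at most $n$ form a space of dimension $m\binom{n+2}2$. The vanishing of $(RL)_j$ for all $j\ne i$ imposes at most $(m-1)\binom{n+d+2}2$ linear conditions. For $n$ large in terms of $m$ and $d$ there is a solution $R\ne0$. Since $L$ is monic in $D_t$, we have $RL\ne0$. Clearing denominators gives (a).

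For (b), choose a solution of \eqref{RL} for which $Q_i$ has the least degree in $D_t$. The Ore domain $\mathcal O[D_y]$ has a skew field of fractions $\mathbb D$, and every right ideal of $\mathbb D[D_t]$ is principal \cite[Chapters 1 and 2]{MR}. Let $P$ generate the right ideal generated by the entries of $R_i$. Then $R_i=PR'$, and hence $Q_i=PQ'$ with $R'L=Q'\mathbf e_i$. After clearing denominators on the left, minimality shows that $P$ has degree zero and is a unit. So $R_iS'=1$ for a column $S'$ over $\mathbb D[D_t]$. Clearing denominators on the right gives (b).
\end{proof}

Given $\ww$, $\bb$ and a real number $X$, we define the \emph{weight} of a monomial $q(t,y)\tau^j\eta^k$ as
\[
\deg_{\ww,\bb}q+j(X-\bb)+kX .
\]
We call $X$ a \emph{corner} if the symbol of some $Q_i$ has two monomials of maximal weight with different total degrees $j+k$. For fixed $\ww$ and $\bb$ there are finitely many corners.

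\begin{lemma}\label{corner}
Let $Q_1,\dots,Q_m$ satisfy \eqref{RL} and have order at most $n$. Suppose that $X\ge\Phi(\ww,\bb)$, that $X>\max(\ww,\bb+\vartheta)$, and that $X$ is not a corner. Then $\Phi(\ww,\bb)<X$, and
\[
\deg_{\ww,\bb}e_k\le kX+\max_{l<n}\deg_{\ww,\bb}e_l\qquad(k\ge0).
\]
\end{lemma}

\begin{proof}
Fix $i$. Let $\mathsf m$ be the maximal weight in $Q_i$, and let $j_0$ be the total degree of the monomials having this weight. Let $Q^{(j)}$ be the part of $Q_i(\zeta)$ that is homogeneous of degree $j$, taken at $\zeta=(-\theta,1)$. By \eqref{RL}, $Q_i(\zeta)\sum_k\mathbf e_ie_k=R_i(\zeta)\Id$ is a polynomial in $\zeta$. Therefore
\[
\sum_jQ^{(j)}\mathbf e_ie_{k+j-j_0}=0\qquad(k\ge n).
\]
The term of $Q^{(j_0)}$ without derivatives has degree exactly $\mathsf m-j_0X$. Every other term of any $Q^{(j)}$ raises degrees by less than $\mathsf m-jX$. For the terms with derivatives this follows from $X>\max(\ww,\bb+\vartheta)$. Thus the numbers $a_k=\deg_{\ww,\bb}e_k-kX$ satisfy, for some $c>0$,
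\[
a_k\le\max_{|l-k|\le n}a_l-c\qquad(k\ge n).
\]

Starting from an index $k$ with $a_k$ finite, we can take steps of length at most $n$, each increasing $a$ by at least $c$, until we reach an index less than $n$. This must happen, because $\limsup a_l/l\le0$. It takes at least $k/n-1$ steps. Hence
\[
a_k\le\max_{l<n}a_l-c\max(k/n-1,0),
\]
which gives both assertions.
\end{proof}

\begin{proposition}\label{iota}
The irregularity $\iota$ is the supremum of $\max(1,\Phi(1,1-\vartheta))$ over all shrinking sequences.
\end{proposition}

\begin{proof}
Take all degrees at $(1,1-\vartheta)$. If $(\mathrm L_\alpha)$ holds, then $\Phi\le\alpha$ by Remark \ref{transfer}.

Conversely, let $1<\alpha<\alpha'<\iota$ and put $N=r(2n_0+1)$. Since $(\mathrm L_{\alpha'})$ fails, there are $k$ and a sequence of arcs of fixed class with
\[
h^{\alpha'k+2N}|e_k(t_0,g(t_0))|\to\infty .
\]
By \eqref{crude}, $h\to0$. Replace $I$ by a subinterval of length $h^c|I|$ containing $t_0$. This replaces $h$ by $h^{1+c}$ and gives a shrinking sequence. If $c$ is small, then $\deg e_k>kX+N$ for all $X$ slightly greater than $\alpha$.

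On the other hand, $\deg e_l\le N$ for $l<n_0$, by \eqref{crude}. If $\Phi\le\alpha$, we choose such an $X$ which is not a corner and contradict Lemmas \ref{reduce}(a) and \ref{corner}. Hence $\Phi>\alpha$.
\end{proof}

\subsection{An unstable edge}

\begin{proposition}\label{edge}
Let $\Phi(1,1-\vartheta)>\alpha_0>1$, and let $Q_1,\dots,Q_m$ satisfy \eqref{RL}. There are $i$, $\bb\ge0$, $\ww\ge\bb+\vartheta$, $X>\alpha_0\ww$ and $\varkappa\in(0,1)$ with the following property. The symbol of $Q_i$ has at least two monomials $q\tau^j\eta^k$ of maximal weight, and $\varkappa j+k$ has the same value for all of them.
\end{proposition}

\begin{proof}
Take $\alpha$ with $\alpha_0<\alpha<\Phi(1,1-\vartheta)$, and put
\[
F(\bb)=\Phi(\bb+\vartheta,\bb)-\alpha(\bb+\vartheta).
\]
Then $F(1-\vartheta)>0$. At $(\ww,\bb)=(\vartheta,0)$ we have $\deg p=0$ and $\deg e_0\le0$, and $L_j$ raises degrees by at most $j\vartheta$. So $\Phi(\vartheta,0)\le\vartheta$ and $F(0)<0$.

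By bisection there are $\bb_2<\bb_1$, as close as we wish, with $F(\bb_2)<0\le F(\bb_1)$. Put $\ww=\bb_1+\vartheta$, and take them so close that $\alpha(\bb_2+\vartheta)>\alpha_0\ww$. Let
\[
F_1(\bb)=\Phi(\ww,\bb)-\alpha(\bb+\vartheta),\qquad\bb_*=\inf\{\bb\in[\bb_2,\bb_1]:F_1(\bb)\ge0\}.
\]
We have $F_1(\bb_1)\ge0$, and $F_1(\bb_2)<0$ by \eqref{mono}. By \eqref{lip}, $F_1(\bb_*)\ge0$. Thus $\bb_*>\bb_2$, and for $\bb_2\le\bb<\bb_*$
\[
\Phi(\ww,\bb)=\alpha(\bb_*+\vartheta)-\lambda(\bb)(\bb_*-\bb),\qquad\alpha<\lambda(\bb)\le2r .
\]

For $\bb$ near $\bb_*$ this number exceeds $\alpha_0\ww$, so it is a corner by Lemma \ref{corner}. There are finitely many pairs of monomials. Hence the same pair, in the same $Q_i$, has maximal weight along a sequence $\bb\uparrow\bb_*$. Equality of the two weights makes $X$ an affine function of $\bb$, so $\lambda(\bb)$ equals a constant $\lambda>1$ along this sequence.

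Weights are affine in $(\bb,X)$. The pair therefore has maximal weight on the segment joining two points of the sequence. Take $(\bb,X)$ in the interior of this segment. A monomial of maximal weight at this point has maximal weight on the whole segment. Consequently the derivative $(\lambda-1)j+\lambda k$ of its weight along the segment is the same for all such monomials. Take $\varkappa=1-1/\lambda$.
\end{proof}

\section{Well-posedness results}\label{sec:final}

\subsection{Proof of Theorem \ref{main}(i)}

We use the notation of Sections \ref{sec:ell} and \ref{sec:prop}. It is enough to treat data supported in a set of diameter $1$. Indeed, the solution constructed below is supported within a fixed distance of the data, so a partition of unity gives the general case.

Fix $\sigma<s$ as in Theorem \ref{bron}(b), and fix $\gamma^{1+}$ cut-offs equal to $1$ on the supports of the data. Consider first data that are products of these cut-offs with functions whose Fourier transforms have $L^1$ norm at most $1$ and are supported in $|\zeta|\le c_1\xi$. By Theorem \ref{bron}(b) and the closed graph theorem, the solution is supported in a fixed compact set and satisfies
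\begin{equation}\label{apriori}
|\partial^\nu u|\le C^{|\nu|+1}\nu!^\sigma\exp\big(C(c_1\xi)^{1/\sigma}\big).
\end{equation}
We fix $c_1$ so small that the Fourier transform in $x$ satisfies
\begin{equation}\label{tail}
|\partial_t^j\widehat u(t,\eta)|\le Ce^{-c|\eta|^{1/\sigma}}\qquad(|\eta|\ge\xi,\ j\le d).
\end{equation}
We shall prove that
\begin{equation}\label{goal}
|\partial_t^ju|\le C\exp(\xi^{1/s}/\rho)\qquad(j\le d).
\end{equation}

This implies (i). A dyadic decomposition in frequency writes $\gamma^s$ data as a sum of data of the above kind, with $\xi=2^l$ and coefficients $O(e^{-c\xi^{1/s}})$. By \eqref{tail} and \eqref{goal}, the corresponding series of solutions converges, and its sum satisfies $|\partial_t^j\widehat u(t,\eta)|\le Ce^{-c|\eta|^{1/s}}$ for $j\le d$.

\emph{Reduction to an interior maximum.} Let $U(t)=1+\sum_{j<d}\sup_x|\partial_t^ju(t,x)|$. The equation, \eqref{tail} and Bernstein's inequality give $|\partial_t^du|\le C\xi^dU$. So $U$ varies by a bounded factor on intervals of length $\xi^{-d}$, and it is bounded on $[0,\xi^{-d}]$. Taylor's formula on an interval $I$ of length $\xi^{-d-1}$ gives $U\le\xi^C(1+\sup_{I\times\R}|u|)$ on $I$. By \eqref{eps}, it therefore suffices to prove
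\begin{equation}\label{goal2}
|u|\le\exp(C\Lambda\log\xi)\quad\text{for }\xi^{-d}\le t\le T-\xi^{-d},\qquad\Lambda=K\rho_2^2 .
\end{equation}

Let $(t_*,x_*)$ maximise $((T-t)/t)^\Lambda|u|$ over $\xi^{-d}/2\le t\le T$, and put $M=|u(t_*,x_*)|$. If $M\le e^{2K}$, then \eqref{goal2} follows. Suppose that $M>e^{2K}$, so that $\xi^{-d}<t_*<T$. Put
\[
\omega=\frac\Lambda{t_*}+\frac\Lambda{T-t_*},\qquad\delta=\frac K{\rho\omega}.
\]
Then $\delta\le\rho_2^{-2}$ and $\delta\le\min(t_*,T-t_*)/\rho$. By maximality,
\begin{equation}\label{max}
|u|\le Me^{2K/\rho}\quad(|t-t_*|\le\delta),\qquad|u|\le Me^{-\omega(t_*-t)/2}\quad(t_*-\delta\le t\le t_*).
\end{equation}

\emph{Low frequencies.} Let $\eta_1=\min(\omega/\rho,\xi)$, and let $k_0$ be the convolution kernel of $\chi(D_x/2\eta_1)$. Multiply $Lu=f$ by
\[
(t_*-t)^{d-1}\chi\big((t-t_*)/\delta\big)k_0(x_*-x)
\]
and integrate by parts over $t<t_*$. The only boundary term is a nonzero constant multiple of $(k_0*u)(t_*,x_*)$. By \eqref{max}, the term containing $A_{jk}$ is $O(M\eta_1^k\omega^{j-d})=O(M/\rho)$. The remaining terms are $O(1+Me^{-\omega\delta/4})$. Thus $(k_0*u)(t_*,x_*)=o(M)$.

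\emph{High frequencies.} In view of \eqref{tail}, it follows that $\eta_1=\omega/\rho<\xi$. It also follows that one of $O(\log\xi)$ dyadic multipliers satisfies
\[
|\phi(D_x/\eta_0)u(t_*,x_*)|\ge cM/\log\xi,\qquad c\omega/\rho\le|\eta_0|\le C\xi,
\]
where $\phi$ lies in a bounded subset of $C_c^\infty([\frac23,\frac32])$. The constant curve $g=x_*$, the interval $[t_*-\delta,t_*+\delta]$ and $\beta=\rho_1^3$ form an isolated tube for this $\eta_0$.

Since $|u(t_*,\cdot)|\le M$ and $|\eta_0|w\ge K$, we can replace $u$ in the last display by $\chi((t-t_*)/\ell)\chi(y/w)u$. By \eqref{apriori}, the time frequencies $|\tau|>\xi^4$ of this function contribute $O(1)$. Fourier inversion therefore gives a packet $\varphi$ of length $\ell$, with centre $(t_*,0)$, moderate slope $\theta$ and $\frac23\le\eta/\eta_0\le\frac32$, such that
\[
|\pair u\varphi|\ge\xi^{-C}M .
\]

The function $u/(Me^{2K/\rho})$ satisfies \eqref{norm}, and for this function $\varphi$ has size at least $e^{-K/4}$. If $|\theta|>\beta$, then Remark \ref{neumann} applies to $\tL(\zeta)$ with $z=(\theta\eta)^d$ and $\Omega=K\rho^2$. The proof of Lemma \ref{ell} would then show that $\varphi$ is not large. So $\varphi$ belongs to the tube. Proposition \ref{prop} and \eqref{max} give
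\[
\xi^{-C}e^{-K/\rho_1}M\le e^{-K/(10\rho)}M,
\]
which is false for large $\xi$. This proves \eqref{goal2}, and with it (i). \qed

\subsection{Proof of Theorem \ref{main}(ii)}

Let $\alpha_0=s/(s-1)<\iota$. By Proposition \ref{iota}, there is a shrinking sequence with $\Phi(1,1-\vartheta)>\alpha_0$. Choose $Q_j$, $R_j$, $S_j$, $G_j$ as in Lemma \ref{reduce}(b), and then $i$, $\bb$, $\ww$, $X$, $\varkappa$ as in Proposition \ref{edge}. Put $Y=X-\ww$. Then
\begin{equation}\label{Y}
Y>X/s,\qquad X-\bb-\vartheta\ge Y .
\end{equation}

We represent elements of $\mathbb F$ by sequences, and series by their truncations. We pass to a subsequence along which the countably many limits involved are ordinary limits. With truncations of sufficiently high order, the identities of Lemma \ref{reduce} hold for the operator $L$ itself on $I\times\{|y|\le h^\ww\}$, up to any prescribed power of $h$.

\emph{A non-real root.} Choose $(t_1,y_1)$ in the middle half of this box so that every nonzero coefficient $q$ of $Q_1,\dots,Q_m,G_i$ has modulus $\xi^{\deg q+o(1)}$ there. It suffices to maximise the product of their moduli. Let $Q_j^0(\zeta)$ and $G^0(\eta)$ be the symbols of $Q_j$ and $G_i$ at this point and at frequency $-\zeta$.

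Choose $|\eta|\in[\xi^X,2\xi^X]$ so that, for both signs of $\eta$, the polynomial $G^0$ and each coefficient of a power of $\tau$ in each $Q_j^0$ are comparable to their largest terms.

Let $Q^e$ be the sum of the monomials of maximal weight in $Q_i^0$. The number $\varkappa$ is rational, say $\varkappa=n_1/n_2$ in lowest terms, with $n_2\ge2$. Then $Q^e$ is a monomial times a polynomial in $\tau^{n_2}/\eta^{n_1}$ with at least two terms. It therefore vanishes on a curve $\tau^{n_2}=z\eta^{n_1}$, $z\ne0$, on which $|\tau|=\xi^{X-\bb+o(1)}$.

If $n_2\ge3$, the arguments of these roots $\tau$ are spaced by at most $2\pi/3$. If $n_2=2$, the two signs of $\eta$ give arguments spaced by $\pi/2$. We can thus fix the sign of $\eta$ and a root $\tau_0$ with $\ima\tau_0\ge|\tau_0|/2$.

Let $\Gamma$ be a circle with centre $\tau_0$ and radius between $|\tau_0|/8$ and $|\tau_0|/4$, at distance at least $c|\tau_0|$ from the zeros of $Q^e(\cdot,\eta)$ and of all $Q_j^0(\cdot,\eta)$. On $\Gamma$, each of these polynomials has modulus $\xi^{\mathsf m+o(1)}$, where $\mathsf m$ is its maximal weight. By Rouch\'e's theorem, $Q_i^0(\cdot,\eta)$ has $n\ge1$ zeros inside $\Gamma$.

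\emph{An approximate solution.} Let $\eps>0$ be small. Let $B$ be the box with centre $(t_1,y_1)$ and half-sides $\ell=h^{\vartheta+\eps}$ and $w=h^{\ww+\eps}$. Put
\[
\Omega=\xi^{Y-2\eps},\qquad J=\xi^{Y-3\eps}.
\]
By \eqref{Y}, both $\Omega/(\ell|\tau_0|)$ and $\Omega/(w|\eta|)$ are at most $h^{\eps-o(1)}$. The coefficients $q$ vary on $B$ by relative amounts $O(h^{\eps-o(1)})$. Hence, for $\zeta=(\tau,\eta)$ with $\tau\in\Gamma$,
\[
\|{}^tQ_j(\zeta)-Q_j^0(\zeta)\|\le h^{\eps/2}|Q_j^0(\zeta)|,\qquad\|{}^tG_i(\zeta)-G^0(\eta)\|\le h^{\eps/2}|G^0(\eta)| .
\]
By Remark \ref{neumann}, ${}^tQ_j(\zeta)$ has an approximate inverse $E^j$. By \eqref{RL}, $\tL(\zeta)$ is then invertible on $(B,\Omega)$, and the columns of $E$ are ${}^tR_j(\zeta)E^j$.

Let $b_\tau$ be given by Lemma \ref{upgrade}, with $N$ large, for $a=\chi((y-y_1)/w)\,{}^t\mathbf e_i$. Define
\[
v=\frac1{2\pi i}\int_\Gamma\partial_\tau Q_i^0(\tau,\eta)\,e^{i\tau(t-t_1)+i\eta(y-y_1)}\,b_\tau\,d\tau .
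\]
Since ${}^tS_i\,{}^tR_i={}^tG_i$, the value of ${}^tS_i(\zeta)b_\tau$ at $(t_1,y_1)$ is $(1+o(1))G^0(\eta)/Q_i^0(\zeta)$. The integral of $|\partial_\tau Q_i^0/Q_i^0|$ over $\Gamma$ is bounded, so the argument principle gives
\begin{equation}\label{nonzero}
({}^tS_iv)(t_1,y_1)=G^0(\eta)\,(n+o(1)).
\end{equation}
Thus some derivative of $v$ of bounded order is at least $\xi^{-C}$ at this point.

Put $\ell_2=J/(10|\tau_0|)\le\ell$. By Cauchy's theorem, $a$ contributes nothing to $\tL v$. Since $|\tau_0|/4\le\ima\tau\le2|\tau_0|$ on $\Gamma$, we obtain
\begin{equation}\label{decay}
\begin{aligned}
\tL v&=O(e^{-J/2})&&(|t-t_1|\le\ell_2),\\
\partial^\nu v&=O(e^{-J/90})&&(\ell_2/2\le t-t_1\le\ell_2,\ |\nu|\le d).
\end{aligned}
\end{equation}

\emph{The contradiction.} Let $\mathcal F$ be the Banach space of functions supported in a fixed large compact set, with norm $\sup_\nu\sup|\partial^\nu f|/\nu!^s$. Suppose that \eqref{CP}, with $u_j=0$, has a $C^d$ solution for every $f\in\mathcal F$. By uniqueness and the closed graph theorem, $|u|\le C\|f\|_{\mathcal F}$ on compact sets. Take
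\[
f=\chi\big(2(t-t_1)/\ell_2\big)\,\chi_0(x)\,e^{-i(\tau't+\eta'y)}\mathbf e,\qquad|\tau'|+|\eta'|\le\xi^{X+\eps}.
\]
Here $\tau',\eta'$ are real, $\mathbf e$ is a unit vector, and $\chi_0\in\gamma^{1+}$ is a fixed cut-off equal to $1$ near all the arcs. By \eqref{phase}, for $1<\sigma<s$,
\[
\log\|f\|_{\mathcal F}\le C\xi^{(X+\eps)/s}+C\ell_2^{-1/(s-\sigma)} .
\]
We have $\ell_2^{-1}\le\xi^{X-Y+4\eps}$. By \eqref{Y}, the right-hand side is $o(J)$ if $\eps$ and $\sigma-1$ are small.

The solution $u$ vanishes for $t\le t_1-\ell_2/2$. By \eqref{decay},
\[
\pair fv=\big\langle u,\tL\big(\chi((t-t_1)/\ell_2)\,v\big)\big\rangle=O(e^{-J/100}).
\]
So the Fourier transform in $(t,y)$ of $V=\chi(2(t-t_1)/\ell_2)v$ is $O(e^{-J/100})$ for $|\tau'|+|\eta'|\le\xi^{X+\eps}$. On the other hand, Lemma \ref{upgrade} and \eqref{gev} give
\[
|\partial^\nu V|\le e^{J/2}\xi^{(X+\eps/2)|\nu|}\qquad(|\nu|\le J).
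\]
The remaining frequencies therefore contribute $O(e^{-J})$ to any fixed derivative of $V$. Every fixed derivative of $V$ is thus smaller than all powers of $h$. This contradicts \eqref{nonzero} and proves (ii). \qed

\subsection{Explicit Levi conditions}

By Proposition \ref{iota}, it is enough to estimate $\Phi=\Phi(1,1-\vartheta)$ for shrinking sequences. All degrees are now taken at $(1,1-\vartheta)$. We regard $l_j$ as the part of the symbol of $L$, in the coordinates $(t,y)$, that is homogeneous of degree $d-j$. Then
\[
L_j=\sum_\nu\frac1{\nu!}\big(\partial_\zeta^\nu l_{j-|\nu|}\big)D^\nu .
\]
At $\zeta=(-\theta,1)$, the term of index $\nu$ raises degrees by at most $\deg l_{j-|\nu|}+|\nu|$.

\begin{proof}[Proof of Theorem \ref{scalar}]
Suppose that $l_0$ is scalar and that \eqref{Lscalar} holds. By Remark \ref{transfer}, $\deg l_j\le\deg l_0+\alpha j$. So $l_0^{-1}L_j$ raises degrees by at most $\alpha j$. The recurrence $e_k=-l_0^{-1}\sum_{j\ge1}L_je_{k-j}$ gives $\Phi\le\alpha$.

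Now let $m=1$, and suppose that \eqref{Lscalar} fails for some $\alpha>\iota$. Shortening the arcs as in the proof of Proposition \ref{iota}, we find a shrinking sequence, a number $\alpha'>\iota$ and an index $j\ge1$ with $\deg l_j\ge\deg l_0+\alpha'j$. Let $j_0\ge1$ be the largest index maximising $\deg l_j-\alpha'j$. Since $\Phi<\alpha'$, there is also a largest index $k_0$ maximising $\deg e_k-\alpha'k$. As $\alpha'>1$, the term $l_{j_0}e_{k_0}$ has strictly greater degree than every other term in the identity $\sum_jL_je_{j_0+k_0-j}=0$. This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a), $\deg e_0\le q(1-\vartheta)$ and
\[
e_{k+1}=-D_ye_k-e_0(D_t+\theta D_y+B)e_k .
\]
The operator in parentheses raises degrees by at most $\vartheta$. Hence $\Phi\le q(1-\vartheta)+\vartheta\le q$. For uniformly diagonalisable $A$ we can take $q=1$.

In case (b), let $\Gamma=\beta+\max_I|g'|$. By Remark \ref{transfer}, we may restrict to a subinterval of comparable length on which $\beta+|g'|$ is comparable to $\Gamma$. By \eqref{KS}, at most one root lies within $c|g'+\theta|$ of $g'+\theta$. The other roots satisfy $|\lambda_i-g'-\theta|\ge c(\Gamma+|\lambda_i|)$. Thus, for every $k\le d$,
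\[
|l_0|\ge c\,\frac\beta\Gamma\prod_{i=1}^d(\Gamma+|\lambda_i|)\ge c\,\beta\,\Gamma^{d-1-k}\Lambda_k .
\]
The bound $|A_{ik}|\le C\Lambda_k$ holds for the principal coefficients as well. For $j\ge1$, the term $A_{ik}D_t^iD_x^k$ therefore contributes to $l_j$ at most
\[
C\Lambda_k\Gamma^{d-j-k}|I|^{-j}\le C|l_0|\,\beta^{-1}\Gamma^{1-j}|I|^{-j}\le C|l_0|\,h^{-j},
\]
and so does $D_t^d$. As in the preceding proof, $\Phi\le1$.
\end{proof}

\begin{example}
Let $L=D_t^2-a(t,x)D_x^2+b(t,x)D_x$ with $a\ge0$. Then $\iota$ is the infimum of the $\alpha\in[1,2]$ such that
\begin{equation}\label{wave}
|I|^\alpha\max_{t\in I}|b(t,x)|\le C\Big(\max_{t\in I}a(t,x)\Big)^{1-\alpha/2}
\end{equation}
for all intervals $I\subset[0,T]$, locally uniformly in $x$.

Indeed, $l_0=g'^2-a$, $l_1=b+ig''$ and $l_2=0$. On an arc, put $\Gamma=\max_I(|g'|+\sqrt a)\ge\beta$. Then $|l_0|\ge c\beta\Gamma$ and $|g''|\le C\Gamma/|I|$. Since $\sqrt a$ is Lipschitz, \eqref{wave} gives $|b|\le C|I|^{-\alpha}\Gamma^{2-\alpha}$ along the arc, and \eqref{Lscalar} follows.

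Conversely, let $\max_Ia(\cdot,x)\le\beta^2\le1$ and $t'\in I$. The line $g=x+3\beta(t-t')$ is an arc with margin $\beta$ over a subinterval of length $c|I|$ containing $t'$. So \eqref{Lscalar} gives $|b(t',x)|\le C\beta^2(\beta|I|)^{-\alpha}$, which implies \eqref{wave}. If $\max_Ia(\cdot,x)>1$, then \eqref{wave} is trivial.

For $a=t^{2l}$ and $b=t^k$ with $0\le k<l-1$, we get $\iota=(2l-k)/(l+1)$. Hence $s^*=(2l-k)/(l-k-1)$, which is the index found by Ivrii \cite{Iv2}.
\end{example}

\begin{remark}
Theorem \ref{main} makes no assertion at $s=s^*$, nor about $C^\infty$ well-posedness when $\iota=1$. Unlike \cite{GJ}, it requires Gevrey regularity in $t$, which enters through Lemma \ref{upgrade}. The restriction to one space dimension is used in Section \ref{sec:prop}, where the phase of a packet is determined by a single curve. In higher dimensions the index also depends on the geometry of the Hamilton flow, already for double characteristics; see \cite{N4}.
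\end{remark}

\end{document}
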